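\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{problem}[lemma]{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sig}{\mathcal{S}}
\newcommand{\Sy}[1]{\mathfrak{S}(#1)}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cas}{Cas}

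\title[Tensor products and random matrices in total variation]
{Representations of the unitary groups and random matrices: equivalence in total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider two irreducible representations of $U(n)$ with highest weights of size $1/\eps$. For $\eps=o(1/n)$, the moments of a random component of their tensor product are known to fluctuate like those of a sum of two random matrices. We show that for $\eps\le n^{-1-\eta}$ this similarity extends to the individual Littlewood--Richardson coefficients. Under a non-degeneracy assumption, the random highest weight and the rounded spectrum of the sum are close in total variation if and only if $\eps=o(n^{-3/2})$. Beyond this threshold, if one factor has no macroscopic gaps, the probability of a highest weight is still given by an eigenvalue density, once that factor is replaced by a free deconvolution. Hence typical Littlewood--Richardson coefficients are given by hive volumes with relative error $o(1)$. The second result rests on a universality theorem: up to $o(1)$ in total variation, the decomposition depends on such a factor only through its approximate shape and its first $n^{\eta}$ moments.
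\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tensor products in large rank}
The multiplicities in the decomposition
\[ V_\lambda\otimes V_\mu=\bigoplus_\nu c_{\lambda\mu}^\nu\, V_\nu \]
of a tensor product of irreducible representations of $U(n)$ are given by the Littlewood--Richardson rule. Computing them is $\#P$-complete \cite{Nar06}, and for large $n$ the rule says little about their size. Biane \cite{Bia95} proposed to pick a component at random and to compare its highest weight with the spectrum of a sum of two independent random matrices.

Suppose that the entries of $\lambda$ and $\mu$ are of order $1/\eps$. Biane proved that the two objects obey the same law of large numbers if $\eps$ decays faster than every power of $n$. Collins and \'Sniady \cite{CS09} showed that $\eps=o(1/n)$ is enough, and that the Gaussian fluctuations of the moments agree as well. Bufetov and Gorin \cite{BG15,BG18} treated $\eps\asymp1/n$, where the limits differ from those for random matrices. Collins, Novak and \'Sniady \cite{CNS18} proved asymptotic freeness for all $\eps\to0$. Partial results on local statistics are in \cite{Gor17,GP19}.

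None of these theorems gives the value of a multiplicity. For fixed $n$ and $\eps\to0$, multiplicities are asymptotic to volumes \cite{Hec82}. For growing $n$, the strongest result of this type known to us is due to Narayanan \cite{Nar13}. It covers all triples $(\lambda,\mu,\nu)$ lying sufficiently deep in the Horn cone. In particular, it requires gaps much larger than $n^2$ between consecutive entries, hence $\eps\ll n^{-3}$.

In this paper we compare representations with random matrices \emph{in total variation}, that is, for all statistics at once. We do so for $\eps\le n^{-1-\eta}$ with an arbitrary $\eta>0$, which is the range of \cite{CS09} up to the factor $n^\eta$.

\subsection{Shifted weights and the associated random matrix}
A \emph{signature} is a vector $\lambda=(\lambda_1\ge\dots\ge\lambda_n)\in\Z^n$. We put $|\lambda|=\sum\lambda_i$ and $\varrho_i=\frac{n+1}2-i$. The irreducible representation $(\pi_\lambda,V_\lambda)$ has dimension $d_\lambda=\Delta(\lambda+\varrho)/\Delta(\varrho)$, where $\Delta(x)=\prod_{i<j}(x_i-x_j)$. Following \cite{CS09}, but with a centered shift, we attach to it the random matrix
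\[ X(\lambda)=u\,\diag(\lambda+\varrho)\,u^*,\]
where $u$ is Haar distributed on $U(n)$. The summands in a sum of such matrices are always independent. Note that $X(0)$ is not zero: its norm is $\frac{n-1}2$.

\subsection{The measures to be compared}
The highest weight of a random component of $V_\lambda\otimes V_\mu$ has the law
\[ P_{\lambda\mu}(\nu)=\frac{d_\nu}{d_\lambda d_\mu}\,c_{\lambda\mu}^\nu .\]

Let $x=(x_1\ge\dots\ge x_n)$ be the spectrum of $X(\lambda)+X(\mu)$. It lies in the hyperplane $\sum x_i=|\lambda|+|\mu|$. For $n\ge3$ it has a continuous density with respect to $dx_1\cdots dx_{n-1}$, equal to
\begin{equation}\label{eq:density}
\frac{\Delta(x)}{\Delta(\varrho)\,d_\lambda d_\mu}\,J_{\lambda\mu}(x).
\end{equation}
Here $J_{\lambda\mu}(x)$ is the volume of the polytope of \emph{hives} with boundary $(\lambda+\varrho,\mu+\varrho,x)$, see \cite{KT99,CZ18}. The values of this density at the lattice points of the hyperplane,
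\[ Q_{\lambda\mu}(\nu)=\frac{d_\nu}{d_\lambda d_\mu}\,J_{\lambda\mu}(\nu+\varrho),\]
form a probability measure on signatures (Lemma \ref{lem:R}).

We also consider the \emph{rounded spectrum}. This is the vector $\hat\nu\in\Z^n$ with sum $|\lambda|+|\mu|$ for which $\hat\nu+\varrho$ is nearest to $x$. Its law is denoted by $\widehat P_{\lambda\mu}$. Distances are measured by $\|P-Q\|_1=\sum_\nu|P(\nu)-Q(\nu)|$.

\subsection{Assumptions}
Throughout the paper $c_0,\eta\in(0,\frac12]$ are fixed and
\[ 0<\eps\le n^{-1-\eta}.\]
The constants $c,C>0$ depend only on $c_0$, $\eta$ and on integer parameters which do not depend on $n$. We assume that $n$ is large enough in terms of these.

The first assumption says that the two factors are not too degenerate.
\begin{enumerate}
\item[(N)] We have $\eps|\lambda_i|,\eps|\mu_i|\le1/c_0$ for all $i$, and for any intervals $I,I'$ of length $c_0$
\[ \#\{i:\eps\lambda_i\in I\}+\#\{i:\eps\mu_i\in I'\}\le(1-c_0)n.\]
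\end{enumerate}
If the rescaled weights are bounded and have limit distributions, (N) means that the masses of the largest atoms of the two limits add up to less than $1$. Changing the entries by $o(1/\eps)$ preserves (N) with $c_0/2$ in place of $c_0$; we use this without comment.

The second assumption is not needed in Theorem \ref{thm:threshold}. It says that $\lambda$ has no gaps.
\begin{enumerate}
\item[(G)] All $\eps\lambda_i$ lie in $[0,1]$, and each interval $I\subset[0,1]$ of length $|I|\ge n^{-\eta}$ contains at least $c_0|I|^{3/2}n$ of them.
\end{enumerate}
For example, both assumptions hold if the $\eps\lambda_i$ are rounded quantiles of a density on $[0,1]$ bounded below by a multiple of $\sqrt{x(1-x)}$, and the $\eps\mu_i$ are rounded quantiles of any compactly supported law other than a point mass.

\subsection{The main results}
The first theorem determines exactly when a tensor product can be replaced by the sum of the associated random matrices.

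\begin{theorem}\label{thm:threshold}
Assume {\upshape(N)}. Then
\begin{gather}
c\min(1,\eps^2n^3)\le\|P_{\lambda\mu}-Q_{\lambda\mu}\|_1\le C\eps^2n^3+e^{-n/4},\label{eq:A1}\\
\|P_{\lambda\mu}-\widehat P_{\lambda\mu}\|_1\le C\eps n^{3/2}+e^{-n/4}.\label{eq:A2}
\end{gather}
As $n\to\infty$, each of the two distances tends to $0$ if and only if $\eps n^{3/2}\to0$. Each tends to the maximal value $2$ if $\eps n^{3/2}\to\infty$.
\end{theorem}

To go beyond the threshold we prove that the decomposition does not depend on the microscopic structure of a factor. For a polynomial $f$ we write $\|f\|=\max_{[-1,2]}|f|$.

\begin{theorem}\label{thm:universal}
Assume {\upshape(N)}, {\upshape(G)} and $\eps\ge n^{-2}$. Let $\lambda'$ be a signature with $|\lambda'|=|\lambda|$ and $\eps\max_i|\lambda'_i-\lambda_i|\le n^{-\eta}$. Suppose that
\[ \big|\Tr f(\eps X(\lambda'))-\Tr f(\eps X(\lambda))\big|\le n^{-\eta}\|f\| \]
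for all polynomials $f$ of degree at most $n^\eta$. Then
\[ \|P_{\lambda\mu}-P_{\lambda'\mu}\|_1\le n^{-\eta/3}.\]
\end{theorem}

Put $\zeta=\eta/20$. We call a signature $\lambda^\flat$ a \emph{deconvolution} of $\lambda$ if $|\lambda^\flat|=|\lambda|$, $\eps\max_i|\lambda^\flat_i-\lambda_i|\le n^{-\zeta}$, and
\begin{equation}\label{eq:deconv}
\big|\E\Tr f\big(\eps X(\lambda^\flat)+\eps X(0)\big)-\Tr f(\eps X(\lambda))\big|\le n^{-\zeta}\|f\|
\end{equation}
for all polynomials $f$ of degree at most $n^\zeta$. This notion does not involve $\mu$. Informally, one subtracts the free cumulants of a uniform distribution, as in the quantized $R$-transform of \cite{BG15}.

\begin{theorem}\label{thm:main}
Assume {\upshape(N)}, {\upshape(G)} and $n^{-2}\le\eps\le n^{-1-\eta}$. Then $\lambda$ has a deconvolution, and every deconvolution $\lambda^\flat$ satisfies
\[ \|P_{\lambda\mu}-Q_{\lambda^\flat\mu}\|_1\le n^{-c}.\]
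\end{theorem}

The range $\eps<n^{-2}$ is covered by Theorem \ref{thm:threshold}, where no deconvolution is needed.

\subsection{Applications of the main results}\label{subsec:applications}

\subsubsection{Littlewood--Richardson coefficients}

\begin{corollary}\label{cor:LR}
Under the assumptions of Theorem \ref{thm:main},
\[ c_{\lambda\mu}^\nu=\big(1+O(n^{-c})\big)\,\frac{d_\lambda}{d_{\lambda^\flat}}\,J_{\lambda^\flat\mu}(\nu+\varrho)\]
for all $\nu$ outside a set of $P_{\lambda\mu}$-measure at most $n^{-c}$. If only {\upshape(N)} holds and $\eps=o(n^{-3/2})$, then $c_{\lambda\mu}^\nu=(1+o(1))J_{\lambda\mu}(\nu+\varrho)$ outside a set of measure $o(1)$.
\end{corollary}

Hive volumes are log-concave by the Brunn--Minkowski inequality. So although Okounkov's log-concavity conjecture is false \cite{CDW07}, on typical $\nu$ the multiplicity agrees with a log-concave function of $\nu$ up to a factor $1+o(1)$.

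\subsubsection{All statistics at once}

\begin{corollary}\label{cor:coupling}
Assume {\upshape(N)} and $\eps=o(n^{-3/2})$. The random highest weight $\nu$ of $V_\lambda\otimes V_\mu$ and the spectrum $x$ of $X(\lambda)+X(\mu)$ can be coupled so that
\[\max_i|\nu_i+\varrho_i-x_i|\le1\]
with probability tending to $1$.
\end{corollary}

The eigenvalues are spread over a range of order $1/\eps\gg n^{3/2}$, so an error of $1$ is far below their mean spacing.

Our method needs $\eps n$ to decay like a power of $n$. It leaves the following question open.

\begin{problem}
Does Theorem \ref{thm:universal} hold for $\eps\asymp1/n$?
\end{problem}

\subsection{Elements of proof}

\subsubsection{Random matrices as a third tensor factor}
By an identity of Coquereaux and Zuber \cite{CZ18}, $Q_{\lambda\mu}$ describes the decomposition of $V_\lambda\otimes V_\mu\otimes V_\kappa$ for a certain random $\kappa$ with entries $O(n)$. The question is therefore whether $V_\lambda\otimes V_\mu$ absorbs a small third factor.

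\subsubsection{Integration by parts}
Any small traceless perturbation of a sum of two random matrices can be undone by rotating the summands, because they form a quantum expander \cite{Has07}. As in Malliavin calculus, this shows that the law of the sum is smooth. Rotations of the summands were used for a related purpose by Che and Landon \cite{CL19}. Our main tool, Proposition \ref{prop:key}, is a version of this argument for representations. It says that each multiplication of the normalized character by a traceless matrix coefficient of $g\in U(n)$ gains a factor $\eps\sqrt n$ in total variation. Together with an identity in the spirit of Stein's method, this gives Theorem \ref{thm:threshold}.

\subsubsection{Smoothness in the highest weight}
The same estimate controls the effect of adding boxes to $\lambda$. Using the relations between transpositions and Jucys--Murphy elements, we show that this effect is a smooth function of the positions of the boxes. A Taylor expansion along a path from $\lambda$ to $\lambda'$ on which the moments are nearly constant gives Theorem \ref{thm:universal}. Finally, a random component of $V_{\lambda^\flat}\otimes V_\kappa$ has nearly the same moments as $\lambda$, which gives Theorem \ref{thm:main}.

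\subsection{Organization of the paper}
Section \ref{sec:char} collects known facts about characters and box splines. Section \ref{sec:ibp} contains the integration by parts. Theorem \ref{thm:threshold} is proved in Section \ref{sec:absorb}, and Theorems \ref{thm:universal} and \ref{thm:main} in Section \ref{sec:weight}. The corollaries are deduced in Section \ref{sec:appl}.

\section{Characters and box splines}\label{sec:char}

\subsection{Traces and norms}
We write $\tr=\frac1n\Tr$ on $\M_n=\M_n(\C)$, and $\tr_V$ for the normalized trace on $\End(V)$. The traceless part of a matrix is $M^\circ=M-\tr M$, and $\M_n^\circ$ is the space of traceless matrices. The matrix units are $e_{ij}$. The symbol $\|\cdot\|_2$ denotes a Euclidean or Hilbert norm; on $\M_n$ it is defined by $\Tr$.

\subsection{The Fourier algebra}
Let $\chi_\lambda$ be the character of $V_\lambda$, and let $\psi_\lambda=\chi_\lambda/d_\lambda$. The \emph{generating function} of a finitely supported signed measure $p$ on signatures is $\sum p(\nu)\psi_\nu$. That of $P_{\lambda\mu}$ is $\psi_\lambda\psi_\mu$.

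For a finite sum $f(g)=\sum_\nu\Tr(\pi_\nu(g)f_\nu)$, let $\|f\|_A$ be the sum of the trace norms of the $f_\nu$. This is the norm of the Fourier algebra \cite{Eym64}. We use three of its standard properties:
\begin{itemize}
\item it is submultiplicative;
\item a matrix coefficient $\langle\xi,\sigma(g)\xi'\rangle$ of a unitary representation has norm at most $\|\xi\|_2\|\xi'\|_2$;
\item $\|\sum p(\nu)\psi_\nu\|_A=\|p\|_1$.
\end{itemize}
Inner products are linear in the second argument.

\subsection{The box spline}
Let $\Lambda=\{y\in\Z^n:\sum y_i=0\}$ be the root lattice. Its Voronoi cell in the hyperplane $\sum y_i=0$ is
\[ \mathcal C=\{y: y_i-y_j\le1\text{ for all }i,j\}.\]
It has volume $1$ for $dy_1\cdots dy_{n-1}$, and its points satisfy $|y_i|\le1$.

Let $b$ be the density of $\sum_{i<j}t_{ij}(e_i-e_j)$, where the $t_{ij}$ are independent and uniform on $[-\frac12,\frac12]$. For $n\ge3$ it is continuous and symmetric, and its Fourier transform is
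\[ j(z)=\prod_{i<k}\frac{\sin((z_i-z_k)/2)}{(z_i-z_k)/2}.\]
We use two known identities. The first is Kirillov's character formula: for a hermitian $Z$ with eigenvalues $z$,
\begin{equation}\label{eq:kirillov}
\E\, e^{i\Tr ZX(\lambda)}=j(z)\,\psi_\lambda(e^{iZ}).
\end{equation}
The second is the formula of De Concini, Procesi and Vergne \cite{DPV13}, see \cite[Section 2]{McS19}:
\begin{equation}\label{eq:DPV}
J_{\lambda\mu}(x)=\sum_\nu c_{\lambda\mu}^\nu\sum_{\sigma\in\Sy n}\sgn(\sigma)\,b\big(x-\sigma(\nu+\varrho)\big).
\end{equation}

Define class functions $R,R'$ on $U(n)$ by their values at $\diag(e^{iz_k})$:
\[ R=\sum_{y\in\Lambda}b(y)e^{i\langle y,z\rangle},\qquad
R'=\sum_{y\in\Lambda}\Big(\int_{\mathcal C}b(y+y')\,dy'\Big)e^{i\langle y,z\rangle}.\]
Put also
\[ Q'_{\lambda\mu}(\nu)=\frac{d_\nu}{d_\lambda d_\mu}\int_{\mathcal C}J_{\lambda\mu}(\nu+\varrho+y)\,dy.\]
For $R$, parts (a) and (b) of the next lemma are in \cite{CZ18,ER18}.

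\begin{lemma}\label{lem:R}
\begin{enumerate}
\item[(a)] The generating functions of $Q_{\lambda\mu}$ and $Q'_{\lambda\mu}$ are $R\psi_\lambda\psi_\mu$ and $R'\psi_\lambda\psi_\mu$.
\item[(b)] $R$ and $R'$ are convex combinations of the $\psi_\kappa$ with $|\kappa|=0$ and $\max|\kappa_i|\le n$.
\item[(c)] Let $\alpha$ be a random signature with generating function $R\psi_\lambda$. Then the entries of $X(\alpha)$ and of $X(\lambda)+X(0)$ have the same mixed moments up to degree $n-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply $R\chi_\lambda\chi_\mu$ by the Weyl denominator. By \eqref{eq:DPV}, the coefficient of $e^{i\langle\nu+\varrho,z\rangle}$ is $J_{\lambda\mu}(\nu+\varrho)$. The same computation applies to $R'$. This proves (a).

The nonzero points of the lattice dual to $\Lambda$ are given by $z=2\pi k$ with a non-constant $k\in\Z^n$. At least $n-1$ factors of $j$ vanish at such a point. By Poisson summation,
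\begin{equation}\label{eq:SF}
\sum_{y\in\Lambda}b(y)f(y)=\int bf\qquad\text{for polynomials $f$ of degree at most $n-2$}.
\end{equation}
In particular $R(1)=1$, and clearly $R'(1)=1$. Part (a) for $\lambda=\mu=0$ now gives (b). Indeed, $J_{00}\ge0$ on the closed Weyl chamber, which contains each cell $\kappa+\varrho+\mathcal C$, and $J_{00}(x)=0$ unless $\max|x_i|\le n-1$.

By \eqref{eq:kirillov}, the two matrices in (c) have Fourier transforms $jR\psi_\lambda$ and $j^2\psi_\lambda$. By \eqref{eq:SF}, their Taylor expansions at $0$ agree up to degree $n-2$.
\end{proof}

\section{Integration by parts on a pair of orbits}\label{sec:ibp}

In this section we assume (N). Let $\Omega=U(n)\times U(n)$, with the Haar probability measure. For $\omega=(u,\tilde u)\in\Omega$ put
\[ A=\eps\, u\diag(\lambda)u^*,\qquad B=\eps\,\tilde u\diag(\mu)\tilde u^*,\]
and define an operator $L$ on $\M_n$ by
\[ LM=[[M,A],A]+[[M,B],B].\]
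It is positive, has norm at most $C$, and preserves $\M_n^\circ$. Let $\gamma(\omega)$ be its smallest eigenvalue on $\M_n^\circ$.

\subsection{The spectral gap}
The next lemma is a variant of Hastings' theorem \cite{Has07}. We prove it by counting dimensions on Grassmannians, as in \cite{Sza82}. The proof does not use that $\lambda$ and $\mu$ have integer entries.

\begin{lemma}\label{lem:gap}
There is a constant $\gamma_0>0$ such that $\gamma(\omega)\ge\gamma_0$ outside a set of measure at most $e^{-n}$.
\end{lemma}

\begin{proof}
Suppose that $\gamma(\omega)<\gamma_0$. Take a hermitian traceless eigenvector $M$ of $L$ for $\gamma(\omega)$, with eigenvalues $m_i$. In an eigenbasis of $M$,
\[ \sum_{i,j}\big(|A_{ij}|^2+|B_{ij}|^2\big)(m_i-m_j)^2<\gamma_0\sum_i m_i^2 .\]
The weights on the left define a graph with bounded weighted degrees. Cheeger's inequality for this graph gives a projection $p$ of rank $1\le r\le n/2$ with
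\[ \|[p,A]\|_2^2+\|[p,B]\|_2^2\le C\gamma_0^{1/2}r.\]

Cut $\R$ into intervals of length $c_0$, with a uniformly random offset. Let $p_A$ be the block diagonal part of $p$ with respect to the corresponding spectral subspaces of $A$. Two eigenvalues $a_i,a_j$ of $A$ fall into different intervals with probability at most $|a_i-a_j|/c_0$. So for some offset, in an eigenbasis of $A$,
\[ \|p-p_A\|_2^2\le c_0^{-1}\sum_{i,j}|p_{ij}|^2|a_i-a_j|\le c_0^{-1}\sqrt r\,\|[p,A]\|_2 .\]
A rank $r$ projection $q_A$ nearest to $p_A$ can be chosen block diagonal, and $\|p-q_A\|_2\le2\|p-p_A\|_2$. Define $q_B$ in the same way. Then $\|q_A-q_B\|_2\le\theta\sqrt r$, where $\theta=C\gamma_0^{1/8}$.

The number of blocks is bounded. So there are at most $n^C$ choices for the two block structures and for the ranks of $q_A,q_B$ in the blocks. Fix one choice, with block sizes $n_s$ and ranks $r_s$ for $A$. By concavity of $x(1-x)$,
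\[ \sum_s r_s(n_s-r_s)\le\frac{\max_s n_s}{n}\,r(n-r).\]
The rank $r_s$ projections in $\C^{n_s}$ form a Lipschitz image of a ball of radius $\pi/2$ in the space of $r_s\times(n_s-r_s)$ matrices, for the operator norm. Hence they have a $\theta$-net of cardinality $(C/\theta)^{2r_s(n_s-r_s)}$. By (N), there is a deterministic family of at most $(C/\theta)^{2(1-c_0)r(n-r)}$ pairs $(q,\tilde q)$ of rank $r$ projections, one of which satisfies
\begin{equation}\label{eq:close}
\|uqu^*-\tilde u\tilde q\tilde u^*\|_2\le4\theta\sqrt r.
\end{equation}

Fix a pair and condition on $\tilde u$. Realize $uqu^*$ as the projection onto the range of an $n\times r$ standard complex Gaussian matrix $G$. The event $\|G\|\le4\sqrt n$ is independent of this range and has probability at least $\frac12$. On this event, \eqref{eq:close} implies
\[ \|(1-\tilde u\tilde q\tilde u^*)G\|_2^2\le512\,\theta^2r(n-r).\]
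The left side is a sum of $r(n-r)$ independent standard exponential variables. So \eqref{eq:close} has probability at most $(C\theta)^{2r(n-r)}$.

Altogether, the event $\gamma(\omega)<\gamma_0$ has probability at most
\[ n^C\sum_{1\le r\le n/2}(C\theta^{c_0})^{2r(n-r)}.\]
This is at most $e^{-n}$ if $\gamma_0$ is small.
\end{proof}

Fix a real function $f_0\in C_c^\infty(\R)$ which equals $1/x$ from $\gamma_0/2$ up to the bound on $\|L\|$. Put $\Theta=f_0(L)$. Then $L\Theta=1$ on $\M_n^\circ$ whenever $\gamma(\omega)\ge\gamma_0/2$.

\subsection{Sobolev norms}
Let $(\partial_\iota)$ be the left-invariant vector fields on $\Omega$ given by an orthonormal basis of its Lie algebra. For a smooth function $M$ on $\Omega$ with values in a finite-dimensional Hilbert space, put
\[ \nabla M=(\partial_\iota M)_\iota,\qquad \|M\|_{(s)}=\max_{0\le k\le s}n^{-k/2}\|\nabla^kM\|_{L^2(\Omega)}.\]
An operator-valued function $\Gamma:\Omega\to\operatorname{Hom}(\Hil,\Hil')$ is called \emph{tame} if for every $k\ge0$
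\[ \sum_{\iota_1,\dots,\iota_k}\|(\partial_{\iota_1}\cdots\partial_{\iota_k}\Gamma)(\omega)\,y\|_2^2\le C_k\,n^k\|y\|_2^2\qquad(\omega\in\Omega,\ y\in\Hil).\]
By the Leibniz rule, products of tame functions are tame, and $\|\Gamma M\|_{(s)}\le C\|M\|_{(s)}$. Tensoring with an identity operator preserves tameness, with the same constants.

\begin{lemma}\label{lem:sobolev}
\begin{enumerate}
\item[(a)] For a family $M=(M_\iota)$ we have
\[\Big\|\sum_\iota\partial_\iota M_\iota\Big\|_{(s)}\le\sqrt n\,\|M\|_{(s+1)}.\]
\item[(b)] The operators on $\M_n$ of left or right multiplication by $u$, $u^*$, $\tilde u$, $\tilde u^*$, $A$, $B$ are tame. So is $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Laplacian $-\sum\partial_\iota^2$ commutes with every $\partial_\iota$. On its eigenspace with eigenvalue $E$, the map $\nabla$ is $\sqrt E$ times an isometry, so its adjoint has norm at most $\sqrt E$. Hence $\|\nabla^k\sum\partial_\iota M_\iota\|_{L^2}\le\|\nabla^{k+1}M\|_{L^2}$, which gives (a).

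An orthonormal basis $(\xi_\iota)$ of $\mathfrak u(n)$ satisfies $\sum\xi_\iota^*\xi_\iota=\sum\xi_\iota\xi_\iota^*=n$, and $\partial_\iota u=u\xi_\iota$. This proves (b) for the unitaries, hence for $A$, $B$ and $L$. By Duhamel's formula, $e^{i\tau L}$ is tame with constants polynomial in $|\tau|$. Integration against the Fourier transform of $f_0$ shows that $\Theta$ is tame.
\end{proof}

\subsection{A differential identity for highest weight vectors}
Let $v_\lambda\in V_\lambda$ be a unit highest weight vector, and let $E_{ij}$ denote the action of $e_{ij}$. For an integer $r\ge0$, let $\V_r\subset V_\lambda$ be spanned by the weight vectors whose weights $\lambda-\beta$ satisfy
\[ \langle\lambda+\varrho,\beta\rangle\le r(\lambda_1-\lambda_n+n).\]
This space is stable under $E_{ij}$ for $i\le j$. It contains every weight space for which $\beta$ is a sum of at most $r$ roots. By the formula for the Casimir element, $\sum_{i<j}E_{ji}E_{ij}$ acts on the space of weight $\lambda-\beta$ as the scalar $\langle\lambda+\varrho,\beta\rangle-\frac12\|\beta\|_2^2$. Therefore
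\begin{equation}\label{eq:raising}
\sum_{i<j}\|E_{ij}y\|_2^2\le C\eps^{-1}\|y\|_2^2\qquad(y\in\V_r).
\end{equation}

Fix $g\in U(n)$. Put $h=u^*gu$ and $\phi_y=\langle v_\lambda,\pi_\lambda(h)y\rangle$ for $y\in V_\lambda$. Let $D_{ij}$ be the complexified left-invariant vector field in the variable $u$ which corresponds to $e_{ij}$.

\begin{lemma}\label{lem:identity}
We have the identity of $n\times n$ matrices
\[ [\diag(\lambda),h]\,\phi_y=\sum_{i\ge j}he_{ji}\,D_{ij}\phi_y+\sum_{i<j}e_{ji}h\,D_{ij}\phi_y+\sum_{i<j}[h,e_{ji}]\,\phi_{E_{ij}y}.\]
\end{lemma}

\begin{proof}
Define matrices $S,S'$ by
\[ S_{ji}=\langle v_\lambda,\pi_\lambda(h)E_{ij}y\rangle,\qquad S'_{ji}=\langle v_\lambda,E_{ij}\pi_\lambda(h)y\rangle.\]
The operator $\pi_\lambda(h)E_{ij}\pi_\lambda(h)^{-1}$ is the action of $he_{ij}h^{-1}$, so $hS=S'h$. Moreover $S_{ji}-S'_{ji}=D_{ij}\phi_y$. For $i\ge j$ we have $S'_{ji}=\delta_{ij}\lambda_i\phi_y$, because $v_\lambda$ is a highest weight vector. For $i<j$ we have $S_{ji}=\phi_{E_{ij}y}$. These relations determine $S$ and $S'$. Substituting them in $hS=S'h$ gives the lemma.
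\end{proof}

\subsection{The basic estimate}
Fix signs $\epsilon_1,\dots,\epsilon_k\in\{\pm1\}$, a finite-dimensional unitary representation $(\sigma,\Hil)$ of $U(n)$, and a unit vector $\xi\in\Hil$. For $g\in U(n)$ and $\omega\in\Omega$, define a linear functional $\ell_{g,\omega}$ on $\M_n^{\otimes k}\otimes\V_r\otimes\Hil$ by
\begin{multline*}
\ell_{g,\omega}(M_1\otimes\dots\otimes M_k\otimes y\otimes\xi')=\prod_{m=1}^k\Tr(g^{\epsilon_m}M_m)\\
\times\langle v_\lambda,\pi_\lambda(u^*gu)y\rangle\,\langle v_\mu,\pi_\mu(\tilde u^*g\tilde u)v_\mu\rangle\,\langle\xi,\sigma(g)\xi'\rangle .
\end{multline*}
For a smooth function $M$ on $\Omega$ with values in this space, put
\[ \I(M)(g)=\int_\Omega\ell_{g,\omega}(M(\omega))\,d\omega.\]
Expansion in matrix units gives the crude bound
\begin{equation}\label{eq:crude}
\|\I(M)\|_A\le n^k\int_\Omega\|M(\omega)\|_2\,d\omega .
\end{equation}
For traceless tensors much more is true.

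\begin{proposition}\label{prop:key}
For all $k,r\ge0$ there are constants $s,C$, independent of $\sigma$, such that every smooth $M:\Omega\to(\M_n^\circ)^{\otimes k}\otimes\V_r\otimes\Hil$ satisfies
\[ \|\I(M)\|_A\le C\big((\eps\sqrt n)^k+e^{-n/3}\big)\|M\|_{(s)} .\]
\end{proposition}

\begin{proof}
We use induction on $k$. The case $k=0$ is \eqref{eq:crude}. In the induction step, all matrix operations act on the first tensor factor. Assume first that $\epsilon_1=1$, and put $f_{ji}=ue_{ji}u^*$.

Conjugate the identity of Lemma \ref{lem:identity} by $u$, pair it with $M$, and integrate by parts. For any smooth $M$, traceless or not, this gives $\I([M,A])=\I(\D_AM)$, where
\[ \D_AM=-\eps\sum_{i\ge j}D_{ij}(f_{ji}M)-\eps\sum_{i<j}D_{ij}(Mf_{ji})+\eps\sum_{i<j}E_{ij}[f_{ji},M].\]
We claim that
\begin{equation}\label{eq:D}
\begin{aligned}
\|\D_AM\|_{(s)}&\le C\sqrt{\eps n}\,\|M\|_{(s+1)},\\
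\|\Tr\D_AM\|_{(s)}&\le C\eps\sqrt n\,\|M\|_{(s+1)}.
\end{aligned}
\end{equation}
The $D_{ij}$ are obtained from the $\partial_\iota$ by a unitary change of basis, so Lemma \ref{lem:sobolev}(a) applies to the first two sums. Since $\sum_{i,j}\|e_{ji}M\|_2^2=n\|M\|_2^2$, the map $M\mapsto(f_{ji}M)_{i,j}$ is $\sqrt n$ times a tame map. The same holds for $M\mapsto(Mf_{ji})_{i,j}$. So the first two sums contribute at most $C\eps n$ to the first bound. The map $M\mapsto(\Tr f_{ji}M)_{i,j}=u^*Mu$ is tame, so they contribute at most $C\eps\sqrt n$ to the second bound.

The third sum has trace zero. By the Cauchy--Schwarz inequality and \eqref{eq:raising}, the operators $M\mapsto\sum_{i<j}E_{ij}e_{ji}M$ and $M\mapsto\sum_{i<j}E_{ij}Me_{ji}$ have norm at most $C\sqrt{n/\eps}$. The third sum is obtained from them by conjugation with $u$. So it contributes at most $C\sqrt{\eps n}$ to the first bound. This proves \eqref{eq:D}.

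If $\epsilon_1=-1$, multiply the identity of Lemma \ref{lem:identity} by $h^{-1}$ on both sides. This only changes signs and interchanges left and right multiplications in $\D_A$, so \eqref{eq:D} remains true. In the same way $\I([M,B])=\I(\D_BM)$, where $\D_B$ satisfies \eqref{eq:D} and has no third sum.

Now let $M$ be traceless, and put
\[ \T M=\D_A[\Theta M,A]+\D_B[\Theta M,B].\]
Then $\I(L\Theta M)=\I(\T M)$. Splitting $\T M$ into its scalar and traceless parts, we get
\begin{equation}\label{eq:step}
\I(M)=\tr(g^{\epsilon_1})\,\I(\Tr\T M)+\I\big((\T M)^\circ\big)+\I\big((1-L\Theta)M\big).
\end{equation}
The function $\Tr\T M$ has $k-1$ matrix factors, and they are still traceless. Also $\|\tr(g^{\pm1})\|_A=1$. So the first term satisfies the required bound, by \eqref{eq:D} and the induction hypothesis. In the third term, $(1-L\Theta)M$ vanishes when $\gamma(\omega)\ge\gamma_0$. By Lemma \ref{lem:gap} and \eqref{eq:crude}, this term has norm at most $Cn^ke^{-n/2}\|M\|_{(0)}$.

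To the middle term we apply \eqref{eq:step} again, $N$ times in all. By \eqref{eq:D} and \eqref{eq:crude}, the last middle term has norm at most $Cn^k(\eps n)^{N/2}\|M\|_{(N)}$. Since $\eps n\le n^{-\eta}$, this is at most $C\eps^k\|M\|_{(N)}$ if $N\ge2k+4k/\eta$.
\end{proof}

\subsection{Two special cases}
From now on $t=\tr g$. Let $(h_a)$ be an orthonormal basis of the hermitian traceless matrices, and put $g_a=\Tr(gh_a)$. Then
\[ g^\circ=\sum_ag_ah_a,\qquad \bar g_a=\Tr(g^{-1}h_a),\qquad 1-|t|^2=\frac1n\sum_ag_a\bar g_a.\]

\begin{corollary}\label{cor:two}
For any unitary representation $(\pi,W)$ and any $T^{ab}\in\End(W)$,
\begin{multline*}
\Big\|\psi_\lambda\psi_\mu\sum_{a,b}g_a\bar g_b\tr_W\big(\pi(g)T^{ab}\big)\Big\|_A\\
\le C(\eps^2n+e^{-n/3})\Big(\sum_{a,b}\tr_W (T^{ab})^*T^{ab}\Big)^{1/2}.
\end{multline*}
\end{corollary}

\begin{proof}
Let $\Hil=\End(W)$, with the inner product given by $\tr_W$. Let $\sigma$ be left multiplication by $\pi$, and let $\xi=1$. Apply Proposition \ref{prop:key} to the constant function $\sum h_a\otimes h_b\otimes v_\lambda\otimes T^{ab}$. The integral over $\Omega$ produces $\psi_\lambda\psi_\mu$ by Schur's lemma.
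\end{proof}

\begin{corollary}\label{cor:k}
Let $\eps\ge n^{-2}$. Let $T$ be an endomorphism of $(\C^n)^{\otimes k}\otimes V_\lambda$ which commutes with $U(n)$, and write $\mathrm T=\Tr\otimes\tr_{V_\lambda}$. Then
\[ \Big\|\psi_\mu\,\mathrm T\Big[\big((\bar tg-1)^{\otimes k}\otimes\pi_\lambda(g)\big)T\Big]\Big\|_A\le C(\eps\sqrt n)^k\,\mathrm T[T^*T]^{1/2}.\]
\end{corollary}

\begin{proof}
Regard $T$ as an element of $\M_n^{\otimes k}\otimes\End(V_\lambda)$, and put
\[ M(\omega)=\pi_\lambda(u)^*T\pi_\lambda(u)v_\lambda=u^{\otimes k}(Tv_\lambda)(u^*)^{\otimes k}.\]
Since $T$ preserves weights, $M$ takes values in $\M_n^{\otimes k}\otimes\V_k$. By the second expression, $\|M(\omega)\|_2$ is constant and $\|M\|_{(s)}\le C\|M\|_{(0)}$. By the first expression and Schur's lemma, $\|M\|_{(0)}^2=\mathrm T[T^*T]$.

The function to be estimated is $\I(M)$ with each $\Tr(gM_m)$ replaced by
\[ \Tr\big((\bar tg-1)M_m\big)=\bar t\,\Tr(gM_m^\circ)-\frac1n\sum_ag_a\bar g_a\Tr M_m .\]
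Expand the product over $m$, and apply Proposition \ref{prop:key} to each term. The first summand has one traceless factor and contributes $\eps\sqrt n$. The second has two traceless factors, and the map $M_m\mapsto\frac1n\sum_a h_a\otimes h_a\Tr M_m$ has norm at most $\sqrt n$. So it contributes $\sqrt n\,\eps^2n\le\eps\sqrt n$. The exponentially small errors are absorbed because $\eps\ge n^{-2}$.
\end{proof}

\section{Absorption of small representations}\label{sec:absorb}

In this section we assume (N) and prove Theorem \ref{thm:threshold}.

\subsection{Removing one box}
Let $\kappa$ be a partition of $m\ge1$ with at most $n$ parts, so that $\psi_\kappa$ extends to a polynomial on $\M_n$. Put
\[ \psi_\kappa^-(g)=\frac1m\frac{d}{d\tau}\Big|_{\tau=0}\psi_\kappa(g+\tau 1).\]
The sum of the partial derivatives in the eigenvalues annihilates the Vandermonde determinant. In the numerator of Weyl's formula it lowers one exponent at a time, with nonnegative coefficients. Also $\psi_\kappa^-(1)=1$ by homogeneity. So $\psi_\kappa^-$ is a convex combination of the $\psi_{\kappa'}$, where $\kappa'$ is obtained from $\kappa$ by removing a box.

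Let $Y\in\M_n\otimes\End(V_\kappa)$ have the entries $Y_{ji}=E_{ij}-\delta_{ij}m/n$. Up to transposition and centering, this is the matrix with non-commutative entries used in \cite{CS09}. Put
\[ \varphi(T)=\tr_{V_\kappa}(\pi_\kappa(g)T),\qquad \{Z,Z'\}=\varphi\big(\Tr(ZYZ'Y)\big)\quad(Z,Z'\in\M_n).\]
The next lemma shows that the effect of removing a box is of second order in $g^\circ$.

\begin{lemma}\label{lem:stein}
With $H=g^\circ g^{\circ*}$,
\[ m(\psi_\kappa-t\psi_\kappa^-)=m\tr(H)\,\psi_\kappa+\frac1{2n}\Big(\{g^\circ,g^{\circ*}\}+\{g^{\circ*},g^\circ\}-2\{H,1\}\Big).\]
\end{lemma}

\begin{proof}
A matrix $Z$, viewed as an element of the Lie algebra, acts on $V_\kappa$ as $\Tr(ZY)+m\tr Z$. The left side is $\varphi$ of the action of $1-tg^*$. Since $g$ is unitary,
\[ 1-tg^*=\tfrac12(H+\tr H)+\tfrac12(\bar tg-tg^*),\qquad \tr H=1-|t|^2.\]
As $\Tr Y=0$, the left side equals
\begin{equation}\label{eq:lhs}
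m\tr(H)\psi_\kappa+\tfrac12\varphi(\Tr HY)+\tfrac12\varphi\big(\Tr(\bar tg-tg^*)Y\big).
\end{equation}

The commutation relations of $\mathfrak{gl}(n)$ give
\begin{equation}\label{eq:comm}
\{Z,Z'\}-\{Z',Z\}=n\,\varphi\Big(\Tr\big(\tr(Z)Z'-\tr(Z')Z\big)Y\Big).
\end{equation}
We also have $\pi_\kappa(g)Y_{ji}=(g^*Yg)_{ji}\pi_\kappa(g)$. By cyclicity of the trace, it follows that $\{1,1\}=\{g,g^*\}$. Hence
\begin{align*}
n\,\varphi\big(\Tr(\bar tg-tg^*)Y\big)&=\{g^*,g\}-\{g,g^*\}\\
&=\{g^*,g\}+\{g,g^*\}-2\{1,1\}\\
&=\{g^\circ,g^{\circ*}\}+\{g^{\circ*},g^\circ\}-\{1,H\}-\{H,1\}.
\end{align*}
In the last step we used $tg^{\circ*}+\bar tg^\circ+|t|^2-1=-H$. By \eqref{eq:comm}, $\{1,H\}=\{H,1\}+n\varphi(\Tr HY)$. Substitution in \eqref{eq:lhs} finishes the proof.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:absorb}
If $|\kappa|=0$ and $\max|\kappa_i|\le n$, then
\[ \|(\psi_\kappa-1)\psi_\lambda\psi_\mu\|_A\le Cn^2(\eps^2n+e^{-n/3}).\]
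\end{proposition}

\begin{proof}
First let $\kappa$ be a partition of $m\le n^2$ with $\kappa_1\le2n$. The matrix $Y$ is hermitian, with eigenvalues among the numbers $\kappa_i+1-i-m/n$. So $\|Y\|\le3n$. The operator $\Tr Y^2$ is the scalar
\[ \sum_i\kappa_i(\kappa_i+n+1-2i)-m^2/n\le3nm.\]
Thus the moments $y_p=\tr_{V_\kappa}\tr Y^p$ satisfy $y_2\le3m$ and $y_4\le27n^2m$.

The right side of Lemma \ref{lem:stein} has the form $\sum g_a\bar g_b\,\varphi(T^{ab})$, where
\[ T^{ab}=\frac mn\delta_{ab}+\frac1{2n}\Tr\big(h_aYh_bY+h_bYh_aY-2h_ah_bY^2\big).\]
To bound the norm in Corollary \ref{cor:two}, we may enlarge $(h_a)$ to an orthonormal basis of $\M_n$ and then pass to matrix units. The family $\Tr(h_aYh_bY)$ then has squared norm at most
\[ \sum_{i,j,k,l}\tr_{V_\kappa}(Y_{ij}Y_{kl})^*Y_{ij}Y_{kl}=(ny_2)^2.\]
Similarly, the family $\Tr(h_ah_bY^2)$ has squared norm at most $n^2y_4$. So the family $T^{ab}$ has norm at most $m+y_2+\sqrt{y_4}\le Cn\sqrt m$. Corollary \ref{cor:two} gives
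\[ \|(\psi_\kappa-t\psi_\kappa^-)\psi_\lambda\psi_\mu\|_A\le C\frac n{\sqrt m}(\eps^2n+e^{-n/3}).\]
Remove the boxes one at a time, and use $\|t\|_A=1$. For a partition $\kappa$ of $n^2$ with $\kappa_1\le2n$ we obtain
\[ \|(\psi_\kappa-t^{n^2})\psi_\lambda\psi_\mu\|_A\le Cn^2(\eps^2n+e^{-n/3}).\]

Now let $\kappa$ be as in the statement. Apply the last bound to $(\kappa_i+n)_i$ and to $(n,\dots,n)$. Subtract, and multiply by $\det(g)^{-n}$.
\end{proof}

Together with Lemma \ref{lem:R}, this gives
\begin{equation}\label{eq:both}
\|P_{\lambda\mu}-Q_{\lambda\mu}\|_1+\|P_{\lambda\mu}-Q'_{\lambda\mu}\|_1\le C\eps^2n^3+Cn^2e^{-n/3}.
\end{equation}
The upper bound in \eqref{eq:A1} follows.

\subsection{Rounding the spectrum}
We prove \eqref{eq:A2}. Put $\delta=\eps n^{3/2}$. We may assume that $\delta\le1$. Write $[x]=\hat\nu+\varrho$ for the lattice point nearest to $x$. By \eqref{eq:density},
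\[ Q'_{\lambda\mu}(\nu)=\E\Big[\mathbf 1_{[x]=\nu+\varrho}\,\frac{\Delta([x])}{\Delta(x)}\Big].\]
Both $Q'_{\lambda\mu}$ and $\widehat P_{\lambda\mu}$ are probability measures, and $\Delta([x])\ge0$. Hence
\begin{equation}\label{eq:W}
\|Q'_{\lambda\mu}-\widehat P_{\lambda\mu}\|_1\le2\,\E W(x),\qquad W(x)=\min\Big(1,\Big|\frac{\Delta([x])}{\Delta(x)}-1\Big|\Big).
\end{equation}
Let $G=\nabla\log\Delta$. Since $\Delta$ is harmonic, $\|G(x)\|_2^2=\sum_{i\ne j}(x_i-x_j)^{-2}$.

\begin{lemma}\label{lem:fisher}
After removing mass at most $e^{-n}$, the law of $x$ has a density $q$ on the hyperplane such that $\sqrt q\in H^1$ and
\[ \int\|\nabla\sqrt q\|_2^2+\int\|G\|_2^2\,q\le C\delta^2 .\]
\end{lemma}

\begin{proof}
Define $A,B,L,\Theta$ as in Section \ref{sec:ibp}, but with $\lambda+\varrho$ and $\mu+\varrho$. Thus $Z=(A+B)/\eps$ is $X(\lambda)+X(\mu)$. The function
\[ \vartheta=\min\big(1,(2\gamma(\omega)/\gamma_0-1)_+\big)\]
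is $C$-Lipschitz on $\Omega$. Let $\mathfrak m$ be the image of $\vartheta^2d\omega$ under $Z$. It is invariant under conjugation and has mass at least $1-e^{-n}$.

Consider the vector field on $\Omega$ given by
\[ \dot u=\eps[\Theta h_a,A]\,u,\qquad \dot{\tilde u}=\eps[\Theta h_a,B]\,\tilde u.\]
On the support of $\vartheta$ it satisfies $\dot Z=L\Theta h_a=h_a$. Its length is at most $C\eps$. By Lemma \ref{lem:sobolev}, its divergence has $L^2$ norm at most $C\eps\sqrt n$. Integration by parts gives, for every smooth $F$,
\[ \Big|\int\partial_{h_a}F\,d\mathfrak m\Big|\le C\eps\sqrt n\,\|F\|_{L^2(\mathfrak m)}.\]
So $\mathfrak m$ has a density $f$ on the hermitian matrices of trace $|\lambda|+|\mu|$, with finite Fisher information. Summing over $a$, we get $\int\|\nabla\sqrt f\|_2^2\le C\delta^2$.

By Weyl's integration formula, the density of the eigenvalues is $q=\mathrm{const}\cdot\Delta^2f$ on the Weyl chamber, and zero outside. For smooth compactly supported $F$ we have $\int\|\nabla(\Delta F)\|_2^2=\int\Delta^2\|\nabla F\|_2^2$ over the chamber, because $\Delta$ is harmonic and vanishes on the walls. Moreover $F\nabla\Delta=\nabla(\Delta F)-\Delta\nabla F$. Approximating $\sqrt f$ in $H^1$ by smooth invariant functions gives both bounds.
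\end{proof}

Let $z$ be uniform on $\mathcal C$ and independent of $x$. By symmetry, its covariance is a multiple of the identity on the hyperplane $\sum y_i=0$. The multiple is at most $2$, since $|z_i|\le1$. We have
\[ \|q(\cdot+z)-q\|_{L^1}\le2\|\langle z,\nabla\sqrt q\rangle\|_{L^2}.\]
So Lemma \ref{lem:fisher} gives $\E W(x)\le\E W(x+z)+C\delta+Ce^{-n}$.

Fix $x$ with $\|G(x)\|_2\le\frac18$. If $\max|y_i|\le2$, then
\[ \log\frac{\Delta(x+y)}{\Delta(x)}=\langle y,G(x)\rangle+O(\|G(x)\|_2^2).\]
We use this for $y=z$ and for $y=[x+z]-x$. The vector $x+z-[x+z]$ is again uniform on $\mathcal C$. So in both cases $\E_z|\langle y,G(x)\rangle|\le C\|G(x)\|_2$. Therefore $\E_zW(x+z)\le C\min(1,\|G(x)\|_2)$, and for the remaining $x$ this bound is trivial.

Lemma \ref{lem:fisher} now gives $\E W(x)\le C\delta+Ce^{-n}$. With \eqref{eq:both} and \eqref{eq:W}, this proves \eqref{eq:A2}.

\subsection{The lower bounds}
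Let
\[ \Cas(\nu)=\|\nu+\varrho\|_2^2-\|\varrho\|_2^2-|\nu|^2/n\]
be the value of the Casimir element of $\mathfrak{su}(n)$ on $V_\nu$. On $V_\alpha\otimes V_\beta$ this element acts as $\Cas(\alpha)+\Cas(\beta)+2\sum_a\pi_\alpha(h_a)\otimes\pi_\beta(h_a)$. Hence, under $P_{\alpha\beta}$,
\begin{equation}\label{eq:cas}
\E\Cas=\Cas(\alpha)+\Cas(\beta),\qquad\operatorname{Var}\Cas=\frac{4\Cas(\alpha)\Cas(\beta)}{n^2-1}.
\end{equation}
The same formulas hold for $\|X^\circ\|_2^2$, where $X$ is a sum of two independent invariant matrices with fixed spectra.

Let $\nu$ have the law $P_{\lambda\mu}$, and put $Z=\eps^2\Cas(\nu)$. By \eqref{eq:cas}, $\operatorname{Var}Z\le C$. Let $\kappa$ be independent of $\nu$, with generating function $R$. Given both, let $\nu'$ have the law $P_{\nu\kappa}$. Then $\nu'$ has the law $Q_{\lambda\mu}$. By Lemma \ref{lem:R}(c) for $\lambda=0$, the variable $\Cas(\kappa)$ has mean $\|\varrho\|_2^2$ and variance $O(n^4)$. Hence
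\[ \eps^2\Cas(\nu')=Z+m+Z',\qquad m=\eps^2\frac{n(n^2-1)}{12},\]
where $\E[Z'\mid\nu]=0$ and $\E Z'^2\le C\eps^2n^2$.

For $F(z)=\arctan(z-\E Z)$, Taylor's formula gives
\[ \E F(Z+m+Z')-\E F(Z)\ge c\min(1,m)-C\eps^2n^2.\]
The last term is $o(\min(1,m))$. This proves the lower bound in \eqref{eq:A1}.

In the same way, $\eps^2\Cas(x-\varrho)$ has mean $\E Z+m$ and bounded variance. Rounding $x$ changes it by $O(\eps n)=o(1)$. Thus, under both $Q_{\lambda\mu}$ and $\widehat P_{\lambda\mu}$, the statistic $\eps^2\Cas$ has bounded variance and mean $\E Z+m+o(1)$. So neither distance can tend to $0$ unless $m\to0$. If $m\to\infty$, both tend to $2$ by Chebyshev's inequality. The proof of Theorem \ref{thm:threshold} is complete. \qed

\section{Dependence on the highest weight}\label{sec:weight}

In this section we assume (N), (G) and $\eps\ge n^{-2}$.

\subsection{Notation}
Fix a function $F$ on signatures with values in $[-1,1]$. For a class function $f=\sum p(\nu)\psi_\nu$ put $\langle F,f\rangle=\sum p(\nu)F(\nu)$, so that $|\langle F,f\rangle|\le\|f\|_A$. For signatures with $|\alpha|\ge|\lambda|$ define
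\[ \Phi(\alpha)=\big\langle F,\ \bar t^{\,|\alpha|-|\lambda|}\psi_\alpha\psi_\mu\big\rangle .\]
Theorem \ref{thm:universal} asserts that $|\Phi(\lambda)-\Phi(\lambda')|\le n^{-\eta/3}$ for every $F$.

Let $\Sig$ be the set of signatures $\alpha$ with $|\alpha|\ge|\lambda|$ and $\eps\max|\alpha_i-\lambda_i|\le2n^{-\eta}$. All estimates below are uniform in $F$ and in $\alpha\in\Sig$. For $\alpha\in\Sig$ put
\[ a_i=\eps(\alpha_i+\varrho_i),\qquad w_i=\frac1n\prod_{j\ne i}\Big(1+\frac{\eps}{a_i-a_j}\Big).\]
The points $a_i$ lie in $K=[-3n^{-\eta},1+3n^{-\eta}]$.

A row $i$ is \emph{addable} if $\alpha+e_i$ is a signature. In that case $w_i=d_{\alpha+e_i}/(nd_\alpha)$, and otherwise $w_i=0$. The $w_i$ are the Perelomov--Popov weights; compare \cite{CS09,BG15}. A set $J$ of rows is \emph{separated} if its rows are addable and $|a_i-a_j|\ge\eps\sqrt n$ for distinct $i,j\in J$. We write $w_J=\prod_{j\in J}w_j$ and $e_J=\sum_{j\in J}e_j$.

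\begin{lemma}\label{lem:weights}
Addable rows satisfy $w_i\ge n^{-2}$. Each interval $I\subset[0,1]$ with $|I|\ge n^{-\eta/9}$ satisfies $\sum_{a_i\in I}w_i\ge c|I|^{3/2}$.
\end{lemma}

\begin{proof}
For an addable row, $nw_i\ge\prod_{d=2}^n(1-1/d)=1/n$. Next, by partial fractions,
\[ \prod_j\Big(1+\frac\eps{z-a_j}\Big)=1+\eps n\sum_i\frac{w_i}{z-a_i}.\]
Put $y=n^{-\eta/3}$. On the line $\operatorname{Im}z=y$, the Stieltjes transforms of the probability measures $\sum w_i\delta_{a_i}$ and $\frac1n\sum\delta_{a_i}$ thus differ by $O(\eps n/y^2)=O(y)$. So do the densities of their convolutions with the Cauchy law of width $y$. Integrate over the middle half of $I$ and use (G). This gives
\[ \sum_{a_i\in I}w_i\ge c|I|^{3/2}-Cy/|I|.\]
Finally, $y=o(|I|^{5/2})$.
\end{proof}

\subsection{Divided differences}
For a separated set $J$ put
\[ \phi^\alpha(J)=\eps^{-|J|}\sum_{T\subset J}(-1)^{|J\setminus T|}\Phi(\alpha+e_T).\]
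For disjoint sets $S,J$ with $S\cup J$ separated, consider the divided difference
\[ \phi^\alpha[S;J]=\sum_{i\in S}\frac{\phi^\alpha(J\cup\{i\})}{\prod_{j\in S\setminus\{i\}}(a_i-a_j)} .\]

\begin{proposition}\label{prop:dd}
For fixed $k\ge1$, $p\ge2$ and $m\ge0$,
\[ \sum_{|J|=k}w_J\,\phi^\alpha(J)^2\le C,\qquad\sum_{|S|=p,\ |J|=m}w_Sw_J\,\phi^\alpha[S;J]^2\le C.\]
The sums run over the sets for which the terms are defined.
\end{proposition}

\begin{proof}
For the second bound let $k=p+m$. For $T\subset\{1,\dots,k\}$, let $U(n)$ act on $(\C^n)^{\otimes k}\otimes V_\alpha$ only through $V_\alpha$ and the factors indexed by $T$. Let $Z_T$ be the operator equal to $\Phi(\beta)$ on the $\beta$-isotypic component of this action. Put
\[ Z=\sum_T(-1)^{k-|T|}Z_T .\]
This operator is hermitian and commutes with the diagonal action.

Apply Corollary \ref{cor:k} to $Z$, with $\alpha$ in place of $\lambda$. Multiply the function appearing there by $\bar t^{\,|\alpha|-|\lambda|}$, and pair it with $F$. Expanding $(\bar tg-1)^{\otimes k}$ shows that the result is $\mathrm T[Z^2]$. Hence $\mathrm T[Z^2]\le C\eps^{2k}n^k$.

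For a separated set $U$ of $k$ rows, let $Z^U$ be the action of $Z$ on the multiplicity space of $V_{\alpha+e_U}$. The dimension formula gives $d_{\alpha+e_U}/d_\alpha\ge n^kw_U$. Therefore
\begin{equation}\label{eq:ZU}
\sum_Uw_U\|Z^U\|^2\le C\eps^{2k}.
\end{equation}
It remains to show that $\eps^k|\phi^\alpha(U)|$ and $\eps^k|\phi^\alpha[S;J]|$, where $S\cup J=U$, are at most $2\|Z^U\|$.

\emph{Step 1: the multiplicity space.} Decompose the tensor product one factor at a time. This gives an orthonormal basis of the multiplicity space, indexed by the orderings $(i_1,\dots,i_k)$ of $U$. The Jucys--Murphy operators $x_j$ are diagonal in this basis, with eigenvalues $\alpha_{i_j}+1-i_j$. Let $s_j$ be the transposition of the factors $j$ and $j+1$. It satisfies $x_{j+1}=s_jx_js_j+s_j$ and commutes with the other $x_l$, see \cite{AS98,OV96}. Every diagonal operator is a polynomial $f$ in the $x_j$, and
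\begin{equation}\label{eq:hecke}
s_jf=f^{s_j}s_j-\partial_jf,\qquad\partial_jf=\frac{f-f^{s_j}}{x_j-x_{j+1}}.
\end{equation}

In particular $s_j+(x_j-x_{j+1})^{-1}$ maps each basis vector to a multiple of the vector with $i_j$ and $i_{j+1}$ interchanged. Since $U$ is separated, each $\sigma\in\Sy k$ therefore acts, up to $O(n^{-1/2})$, by the corresponding permutation of the orderings, with phases. Different $\sigma$ send a given ordering to different orderings. So any expansion $Z^U=\sum_\sigma f_\sigma\sigma$ with diagonal $f_\sigma$ satisfies
\[ \max_\sigma\|f_\sigma\|\le2\|Z^U\|.\]

\emph{Step 2: an expansion.} Let $\sigma_T$ be the permutation whose one-line notation lists $T$ increasingly, and then its complement increasingly. On the multiplicity space,
\[ Z_T=\sigma_TG_{|T|}\sigma_T^{-1},\qquad G_r=\Phi(\alpha+e_{i_1}+\dots+e_{i_r}).\]
Move $G_{|T|}$ to the left through a reduced word for $\sigma_T$, using \eqref{eq:hecke}. This expresses $\sigma_TG_{|T|}$ as a sum over subwords. A retained letter $s_j$ acts on the function by $f\mapsto f^{s_j}$, and an omitted letter acts by $-\partial_j$. The coefficient of $\sigma$ in $Z_T$ comes from the subwords with product $\sigma\sigma_T$.

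For the identity permutation, only the full word contributes. Summing over $T$, we find that its coefficient in $Z^U$ is $\eps^k\phi^\alpha(U)$. This proves the first bound.

\emph{Step 3: the coefficient of a cycle.} Let $\sigma=s_1s_2\cdots s_{p-1}$. It sends $j$ to $j+1$ for $j<p$, and $p$ to $1$. A subword with product $\sigma\sigma_T$ can exist only if $\sigma\sigma_T\le\sigma_T$ in the Bruhat order, hence in the lexicographic order. So the first entry of $\sigma_T$ which belongs to $\{1,\dots,p\}$ must be $p$. This means that $T=\{p\}\cup T'$ with $T'\subset\{p+1,\dots,k\}$.

For such $T$ we have $\sigma_T=s_{p-1}\cdots s_1\,\sigma'$, where $\sigma'=\sigma_{\{1\}\cup T'}$ is the shortest element of the coset $\Sy p\sigma'$. We use a reduced word of this form. Since $\sigma'$ is shortest, exactly one subword has the product $\sigma\sigma_T=\sigma'$. It omits $s_{p-1},\dots,s_1$ and retains all other letters. Its contribution is
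\[ (-1)^{p-1}\partial_{p-1}\cdots\partial_1\,\Phi\Big(\alpha+e_{i_1}+\sum_{j\in T'}e_{i_j}\Big).\]
Up to sign, this is the divided difference over the rows $i_1,\dots,i_p$. Sum over $T'$, and recall that a divided difference of positive order annihilates constants. We get $f_\sigma=\pm\eps^k\phi^\alpha[S;J]$, where $S=\{i_1,\dots,i_p\}$ and $J=\{i_{p+1},\dots,i_k\}$. This proves the second bound.
\end{proof}

\subsection{Smooth interpolation}
Put $h=n^{-\eta/20}$. For an ordered set of rows $J=(j_1,\dots,j_m)$ write $a_J=(a_{j_1},\dots,a_{j_m})$. Put $\Psi_0^\alpha=\Phi(\alpha)$.

\begin{lemma}\label{lem:smooth}
Fix $N$. For $m\ge1$ and $\alpha\in\Sig$ there are symmetric smooth functions $\Psi_m^\alpha$ on $\R^m$ with the following properties.
\begin{enumerate}
\item[(a)] For each $k\ge0$, the derivatives of $\Psi_m^\alpha$ of order $k$ are $O(h^{-m-k})$.
\item[(b)] $\Psi_m^\alpha(a_J)=\phi^\alpha(J)+O(n^{-N})$ for each separated $J$ of size $m$.
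\item[(c)] If $\alpha,\alpha+e_i\in\Sig$ and $m\ge0$, then on $K^m$
\[ \Psi_m^{\alpha+e_i}=\Psi_m^\alpha+\eps\,\Psi_{m+1}^\alpha(a_i,\cdot)+O(n^{-N}).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be an integer, large in terms of $m$ and $N$. A \emph{window} is an interval of length $2h$ with center in $[0,1]$. We will choose boundedly many rows, called \emph{nodes}, with positions $a_i$ in given windows.

The nodes are drawn independently, each from the weights $w_i$ restricted to an interval of length $ch$ in $[0,1]$. These intervals are placed at distance at least $ch$ from each other, and from any bounded number of prescribed points. By Lemma \ref{lem:weights}, the law of each node has density at most $Ch^{-3/2}$ with respect to $(w_i)$. Note that $ch\gg\eps\sqrt n$.

\emph{Step 1: one variable.} Fix a separated $J$ of size $m-1$ and a window $I$. Consider the function $f(i)=\phi^\alpha(J\cup\{i\})$ on the rows $i\notin J$ with $a_i\in I$ for which it is defined. We claim that it is within $O(n^{-N})$ of a polynomial in $a_i$ of degree less than $p$.

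Draw a set $S$ of $p$ nodes in $I$, away from $J$. We use Proposition \ref{prop:dd}, Markov's inequality, and the bound $w_j\ge n^{-2}$ for the rows which are not nodes. For a suitable $S$ they give
\[ \phi^\alpha[S';J]=O(n^mh^{-3p/4})\]
for $S'=S$, and for all $S'$ obtained from $S$ by replacing one node, whenever the left side is defined.

Let $f_1$ be the polynomial of degree at most $p-2$ which interpolates $f$ at $p-1$ of the nodes. Subtracting $f_1$ from $f$ does not change these divided differences. The bound for $S$ shows that $f-f_1=O(n^mh^{p/4-1})$ at the remaining node. For any other row $i$, replace the node nearest to $a_i$ by $i$. The points of the resulting set $S'$ have mutual distances of order $h$. So the bound for $S'$ gives the same estimate at $i$. This proves the claim for large $p$.

\emph{Step 2: several variables.} Fix a cube $I_1\times\dots\times I_m$ made of windows. Draw a system $\mathcal N$ of $p$ nodes in each $I_r$. Let $f_{\mathcal N}$ be the polynomial of degree less than $p$ in each variable which interpolates $\phi^\alpha$ on the product grid. The Lagrange coefficients are bounded on the cube. Let $J$ be separated, with $a_J$ in the cube. If its points are at distance at least $ch$ from the nodes, then Step 1, applied to one variable at a time, gives
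\begin{equation}\label{eq:interp}
\phi^\alpha(J)=f_{\mathcal N}(a_J)+O(n^{-N}).
\end{equation}

For a general $J$, take a second system $\mathcal N'$, away from both $J$ and $\mathcal N$. By \eqref{eq:interp}, $f_{\mathcal N}-f_{\mathcal N'}=O(n^{-N})$ on the grid of $\mathcal N'$, hence on the cube. Since \eqref{eq:interp} holds for $J$ and $\mathcal N'$, it holds for $J$ and $\mathcal N$ too.

By the first bound of Proposition \ref{prop:dd}, we can choose $\mathcal N$ so that $\phi^\alpha=O(h^{-3m/4})$ on its grid. Then $f_{\mathcal N}$ satisfies (a) on the cube. Glue these polynomials with a smooth partition of unity on $K^m$ at the scale $h$, and symmetrize. This gives (a) and (b).

\emph{Step 3: compatibility.} If $i\notin J$ and $J\cup\{i\}$ is separated for $\alpha$, then $J$ is separated for $\alpha+e_i$, and
\[ \phi^{\alpha+e_i}(J)=\phi^\alpha(J)+\eps\,\phi^\alpha(J\cup\{i\}).\]
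So (c) holds at these points $a_J$. Apply Lemma \ref{lem:weights} at the scale $h^2=n^{-\eta/10}$. Within distance $Ch^2$ of any point of $K^m$, there is a product grid of such points, with $p$ nodes in each variable and spacing at least $ch^2$. On that neighborhood, by (a), the error in (c) differs from its Taylor polynomial of degree $p-1$ by $O(h^{p-m-1})$. This polynomial is $O(n^{-N})$ on the grid, hence on the whole neighborhood.
\end{proof}

\subsection{A path with nearly constant moments}
Let $\lambda'$ be as in Theorem \ref{thm:universal}. For $x\in\varrho_1+\Z$ let $H_\alpha(x)=\#\{i:\alpha_i+\varrho_i>x\}$. For $\alpha\in\Sig$ define the signed measure
\[ \xi_\alpha=\eps\sum_x\big(H_{\lambda'}(x)-H_\alpha(x)\big)\delta_{\eps x}.\]
It is supported in $K$ and has total variation at most $n$. Moreover
\[ \xi_{\lambda'}=0,\qquad \xi_\alpha=\xi_{\alpha+e_i}+\eps\delta_{a_i}.\]
Let $T_q$ be the Chebyshev polynomials of the interval $[-1,2]$. Put $\theta=n^{-\eta/2}\log n$.

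\begin{lemma}\label{lem:path}
There is a path from $\lambda$ to $\lambda'$ in $\Sig$, with at most $Cn/\eps$ steps, each of which adds or removes one box, such that all its members $\alpha$ satisfy
\[ \Big|\int T_q\,d\xi_\alpha\Big|\le C\theta\qquad\text{for }0\le q\le h^{-2}.\]
\end{lemma}

\begin{proof}
Let $S_q$ be the polynomial with $S_q(x+\eps)-S_q(x)=\eps T_q(x)$ and $S_q(0)=0$. By Markov's inequality for polynomials, $\|S_q'-T_q\|\le C\eps q^2\|S_q'\|$. So $\|S_q'\|\le2$. Summation by parts gives
\[ \int T_q\,d\xi_\alpha=\Tr S_q(\eps X(\lambda'))-\Tr S_q(\eps X(\alpha)).\]
For $\alpha=\lambda$ this is $O(n^{-\eta})$, by the assumption on $\lambda'$.

For $\tau\in[0,1]$ put $H_\tau=(1-\tau)H_\lambda+\tau H_{\lambda'}$. Let $u_1,\dots,u_n$ be independent and uniform on $(0,1)$, and define
\[ l_i(\tau)=\min\{x:H_\tau(x)<i-u_i\}.\]
As $\tau$ grows, $l_i(\tau)$ moves monotonically from $\lambda_i+\varrho_i$ to $\lambda_i'+\varrho_i$. The expected number of indices with $l_i(\tau)>x$ is $H_\tau(x)$. So the mean of $\sum_iS_q(\eps l_i(\tau))$ is an affine function of $\tau$.

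For fixed $\tau$, the variables $\eps l_i(\tau)$ are independent. They range over intervals in $K$ with disjoint interiors, each of length at most $n^{-\eta}$. By Hoeffding's inequality, $\sum_iS_q(\eps l_i(\tau))$ is within $\theta$ of its mean, except with probability $2e^{-c\log^2n}$.

We restrict $\tau$ to multiples of $n^{-10}$. Between two consecutive times, a given $l_i$ changes with probability at most $n^{-10}\sum_j|\lambda_j-\lambda_j'|\le n^{-7}$. Hence we can fix the $u_i$ so that the deviations are at most $\theta$ at all these times and for all $q\le h^{-2}$, and so that at most one $l_i$ changes between consecutive times.

The function $H_\tau$ decreases by at most $1$ per site. So $l_i(\tau)-l_j(\tau)\ge j-i-1$ for $i<j$. Thus the integers $\beta_i=l_i(\tau)-\varrho_i$ satisfy $\beta_j\le\beta_i+1$ for $i<j$. The vector $\beta$ therefore lies between the decreasing vector $(\min_{j\le i}\beta_j)_i$ and the same vector plus $1$, and so does its decreasing rearrangement. Passing to the rearrangement changes our sums by at most $2\eps n\le\theta$.

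Between consecutive times, we move the entry of $\beta$ which changes in unit steps. Each step changes the rearrangement by one box, and together these steps change our sums by at most $2n^{-\eta}$. This gives a path of $\sum|\lambda_i-\lambda_i'|$ steps. It satisfies the required bound, and $\eps\max|\alpha_i-\lambda_i|\le n^{-\eta}$ along it.

It remains to ensure that $|\alpha|\ge|\lambda|$. The bound for $q=0$ gives $|\alpha|\ge|\lambda|-C\theta/\eps$. Add $r=\lceil C\theta/(\eps n)\rceil$ to all entries along the path. Join the new endpoints to $\lambda$ and $\lambda'$ by $r$ full columns, one box at a time. This changes our sums by $O(\eps nr)=O(\theta)$, and the new path lies in $\Sig$.
\end{proof}

\subsection{Proof of the universality theorem}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
We have $h^{-2}\theta=n^{-2\eta/5}\log n$. Fix an integer $M$ such that $nh^{-2}(h^{-2}\theta)^M\le n^{-1}$ for large $n$. We use Lemma \ref{lem:smooth} with $N=M+5$.

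Expand $\Psi_m^\alpha$ in products of Chebyshev polynomials on $[-1,2]^m$. By Lemma \ref{lem:smooth}(a), for each fixed $k$ the coefficient of $T_{q_1}\otimes\dots\otimes T_{q_m}$ is
\[ O\Big(h^{-m}\prod_r(1+hq_r)^{-k}\Big).\]
So the absolute values of the coefficients have sum $O(h^{-2m})$. The terms with some $q_r>h^{-2}$ contribute less than any power of $n$. Hence, if $\xi$ is the measure of a member of the path from Lemma \ref{lem:path}, and $x\in K$, then
\begin{equation}\label{eq:pair}
\big|\langle\Psi_m^\alpha,\ \delta_x^{\otimes(m-j)}\otimes\xi^{\otimes j}\rangle\big|\le Ch^{-2m}\theta^j .
\end{equation}

Consider the Taylor polynomial based at $\alpha$ and evaluated at $\lambda'$,
\[ \mathcal E(\alpha)=\sum_{m=0}^M\frac1{m!}\langle\Psi_m^\alpha,\xi_\alpha^{\otimes m}\rangle .\]
Then $\mathcal E(\lambda')=\Phi(\lambda')$, and $\mathcal E(\lambda)=\Phi(\lambda)+O(h^{-2}\theta)$ by \eqref{eq:pair}.

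Let $\alpha$ and $\alpha+e_i$ be neighbors on the path, and put $\xi=\xi_{\alpha+e_i}$. By Lemma \ref{lem:smooth}(c),
\[ \mathcal E(\alpha+e_i)=\sum_{m=0}^M\frac{\langle\Psi_m^\alpha,\xi^{\otimes m}\rangle+\eps\langle\Psi_{m+1}^\alpha,\delta_{a_i}\otimes\xi^{\otimes m}\rangle}{m!}+O(n^{-5}).\]
On the other hand, $\xi_\alpha=\xi+\eps\delta_{a_i}$. The binomial formula and \eqref{eq:pair} give
\[ \mathcal E(\alpha)=\sum_{m=0}^M\frac{\langle\Psi_m^\alpha,\xi^{\otimes m}\rangle}{m!}+\sum_{m=0}^{M-1}\frac{\eps\langle\Psi_{m+1}^\alpha,\delta_{a_i}\otimes\xi^{\otimes m}\rangle}{m!}+O(\eps^2h^{-4}).\]
Therefore
\[ |\mathcal E(\alpha+e_i)-\mathcal E(\alpha)|\le C\big(\eps h^{-2}(h^{-2}\theta)^M+\eps^2h^{-4}+n^{-5}\big).\]
The path has at most $Cn/\eps\le Cn^3$ steps. Summing over them, we get
\[ |\Phi(\lambda)-\Phi(\lambda')|\le C\big(h^{-2}\theta+n^{-1}+\eps nh^{-4}\big)\le n^{-\eta/3}.\qedhere\]
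\end{proof}

\subsection{Existence of a deconvolution}

\begin{lemma}\label{lem:exists}
The signature $\lambda$ has a deconvolution.
\end{lemma}

\begin{proof}
Put $D=n^\zeta$, $r=n^{-\eta/2}$ and $x_i=\eps\lambda_i$. Let $\mathcal P$ be the space of real polynomials of degree less than $D$, with the norm $\|q\|_\infty=\max_{[0,1]}|q|$. By Markov's inequality, on $[-D^{-2},1+D^{-2}]$ we have
\[ |q|\le C\|q\|_\infty,\qquad |q'|\le CD^2\|q\|_\infty.\]
In particular $|q|\ge\frac12\|q\|_\infty$ on an interval of length $cD^{-2}$ in $[0,1]$. By (G),
\begin{equation}\label{eq:norming}
\frac1n\sum_iq(x_i)^2\ge cD^{-3}\|q\|_\infty^2 .
\end{equation}

For $p\in\mathcal P$ with $\|p\|_\infty\le r$, define the real vector $\lambda^p$ by $\eps\lambda^p_i=x_i+p(x_i)$. It is weakly decreasing, since $|p'|<1$. We define $X(\lambda^p)$ by the same formula as for signatures. Consider the linear functional on $\mathcal P$
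\[ \Gamma_p(q)=\frac1n\Big(\E\Tr f\big(\eps X(\lambda^p)+\eps X(0)\big)-\Tr f(\eps X(\lambda))\Big),\qquad f'=q.\]
By Weyl's inequality, the eigenvalues of the two matrices are within $\eps n$ of $x_i+p(x_i)$ and of $x_i$, respectively. Hence
\[ \Gamma_p(q)=\frac1n\sum_iq(x_i)p(x_i)+O\big((\eps n+D^2r^2)\|q\|_\infty\big).\]
We have $\eps n+D^2r^2=o(D^{-3}r)$. So \eqref{eq:norming} gives $\Gamma_p(p)>0$ whenever $\|p\|_\infty=r$. The map $p\mapsto\Gamma_p$ is continuous. By Brouwer's theorem, $\Gamma_p=0$ for some $p$ in the ball.

For this $p$, the choice $q=1$ shows that $\sum\lambda_i^p=|\lambda|$. Round the entries of $\lambda^p$ down, and add $1$ to as many initial entries as are needed to restore the sum. The result is a signature $\lambda^\flat$. Each entry has changed by at most $1$, so the left side of \eqref{eq:deconv} is at most $C\eps nD^2\|f\|\le n^{-\zeta}\|f\|$. Also $\eps\max|\lambda_i^\flat-\lambda_i|\le r+\eps\le n^{-\zeta}$.
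\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence is Lemma \ref{lem:exists}. Let $\lambda^\flat$ be any deconvolution. Let $\alpha$ be a random signature with generating function $R\psi_{\lambda^\flat}$. By Lemma \ref{lem:R}(a),
\[ Q_{\lambda^\flat\mu}=\E\,P_{\alpha\mu}.\]
Put $\eta'=\zeta/10$ and $D=n^{\eta'}$. Our assumptions remain true with $\eta'$ in place of $\eta$. We show that, with probability at least $1-C/D$, the signature $\lambda'=\alpha$ satisfies the hypotheses of Theorem \ref{thm:universal} for $\eta'$.

The difference $\alpha-\lambda^\flat$ is a weight of some $V_\kappa$ from Lemma \ref{lem:R}(b). So $|\alpha|=|\lambda|$, and
\[ \eps\max_i|\alpha_i-\lambda_i|\le n^{-\zeta}+\eps n\le n^{-\eta'}.\]

Let $f$ have degree at most $D$. By Lemma \ref{lem:R}(c), $\Tr f(\eps X(\alpha))$ has the same mean and variance as $\Tr f(\eps X(\lambda^\flat)+\eps X(0))$. The mean is controlled by \eqref{eq:deconv}. For the variance we may take $X(\lambda^\flat)$ diagonal. The trace is then a function of the unitary matrix in $X(0)$, and its gradient has norm at most $\eps n^{3/2}\|f'\|$. The Laplacian on $SU(n)$ has spectral gap at least $n/2$. So the variance is at most $2(\eps n)^2\|f'\|^2$.

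Apply this to the polynomials $T_q$ with $q\le D$, for which $\|T_q'\|\le D^2$. With probability at least $1-C/D$, all the traces $\Tr T_q(\eps X(\alpha))$ are within $\eps nD^3$ of their means. The Chebyshev coefficients of $f$ are at most $2\|f\|$ in absolute value. So on this event
\[ \big|\Tr f(\eps X(\alpha))-\Tr f(\eps X(\lambda))\big|\le(n^{-\zeta}+4\eps nD^4)\|f\|\le n^{-\eta'}\|f\|\]
for all $f$ of degree at most $D$. Theorem \ref{thm:universal} now gives
\[ \|P_{\lambda\mu}-Q_{\lambda^\flat\mu}\|_1\le\E\|P_{\lambda\mu}-P_{\alpha\mu}\|_1\le n^{-\eta'/3}+C/D\le n^{-c}.\qedhere\]
\end{proof}

\section{Applications to multiplicities and highest weights}\label{sec:appl}

\subsection{Littlewood--Richardson coefficients}

\begin{proof}[Proof of Corollary \ref{cor:LR}]
Suppose that $\|P-Q\|_1\le\delta$. By Markov's inequality, $|Q(\nu)/P(\nu)-1|\le\sqrt\delta$ outside a set of $P$-measure at most $\sqrt\delta$. In our case
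\[ \frac{Q_{\lambda^\flat\mu}(\nu)}{P_{\lambda\mu}(\nu)}=\frac{d_\lambda\,J_{\lambda^\flat\mu}(\nu+\varrho)}{d_{\lambda^\flat}\,c_{\lambda\mu}^\nu}.\]
So the first statement follows from Theorem \ref{thm:main}. The second follows in the same way from \eqref{eq:A1}, with $\lambda$ in place of $\lambda^\flat$.
\end{proof}

\subsection{The coupling}

\begin{proof}[Proof of Corollary \ref{cor:coupling}]
By \eqref{eq:A2}, we can couple $\nu$ with the rounded spectrum $\hat\nu$ so that they are equal with probability $1-o(1)$. Then sample $x$ conditionally on $\hat\nu$. The vector $x-\hat\nu-\varrho$ lies in the Voronoi cell $\mathcal C$, so its coordinates are at most $1$ in absolute value.
\end{proof}

\end{document}
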